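# The correlation energy of heavy atoms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hartree–Fock energy of a neutral atom of large atomic number $Z$ exceeds the true ground state energy by an amount of exact order $Z\ln Z$. This is the order predicted in the physics literature. The earlier rigorous bounds are $O(Z^{5/3-\delta})$ with a small $\delta>0$. The proof applies the multi-scale analysis developed for the Scott correction to the electron repulsion itself. It rests on a local correlation inequality that needs no spectral gap, and on a semi-classical bound for the density of states of the Hartree–Fock operator.

## 1. Introduction and main results

We study the error made when the electrons of a heavy atom are described by a single Slater determinant. This error is the correlation energy. It is invisible in the three known terms of the large-$Z$ expansion of the energy, and its order of magnitude has not been established rigorously.

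Let $\mathfrak H=L^2(\mathbb R^3;\mathbb C^2)$. The neutral atom with atomic number $Z\in\mathbb N$ is described by
$$H=\sum_{i=1}^Z\Big(-\Delta_i-\frac Z{|x_i|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}$$
on $\bigwedge^Z\mathfrak H$. The Hamiltonian in atomic units is unitarily equivalent to $2H$. Let $E(Z)$ be the bottom of the spectrum of $H$. Let $E^{\rm HF}(Z)$ be the infimum of $\langle\Phi,H\Phi\rangle$ over normalised Slater determinants $\Phi$.

**Theorem 1 (Order of the correlation energy).** *There are constants $c,C,Z_0>0$ such that for all $Z\ge Z_0$,*
$$c\,Z\ln Z\le E^{\rm HF}(Z)-E(Z)\le C\,Z\ln Z .$$

**Remark 2.**

1. No symmetry is imposed on the determinant, and nothing is assumed about closed shells or a gap at the Fermi level.
2. The proof also bounds the excitation energy of the true ground state relative to the Hartree–Fock state by $CZ\ln Z$; see (16).
3. We do not prove that $(E^{\rm HF}-E)/(Z\ln Z)$ converges, and so we do not obtain the conjectured constant. We treat neither molecules nor relativistic models.

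The terms of order $Z^{7/3}$, $Z^2$ and $Z^{5/3}$ in $E(Z)$ are the Thomas–Fermi energy [LS2], the Scott correction [H, SW, IS] and the Dirac–Schwinger correction [FS]. Bach [B] proved that $E^{\rm HF}-E=O(Z^{5/3-\delta})$ for $\delta<2/21$, and Graf and Solovej [GS] refined his correlation estimate. We know of no earlier bound near the true order.

The order $Z\ln Z$ was derived heuristically by Kunz and Rueedi [KR]; see also [BCGP]. It is the atomic counterpart of the Gell-Mann–Brueckner logarithm of the electron gas. The rigorous results on correlation energies concern translation invariant systems. See [HPR, BNPSS, CHN] for the mean-field regime on a torus, and [BLPS] for an upper bound in the thermodynamic limit.

Our starting point is the proof of the relativistic Scott correction by Solovej, Østergaard Sørensen and Spitzer [SSS]. There the repulsion is smeared on one length scale and bounded by completing a square, at a cost $Z^{11/6}$. The one-body problem is then treated by a multi-scale analysis going back to Ivrii: each point receives a length $\ell$ and a momentum $f$, and rescaled local estimates are summed.

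We carry this analysis over to the repulsion. Following [FL, B, GS], we write the Coulomb potential as a superposition of interactions inside balls. In each ball we complete a square, with an energy window around the Fermi level adapted to $\ell$ and $f$. Transitions inside the window are controlled by positivity alone, which is why no gap is needed. The other transitions are treated to second order. The bound of pair operators by the excitation energy is a local version of an idea in [HPR], and related squares are completed in [CHN].

### 1.1. Main semi-classical result

By [LS1], a minimising determinant $\Phi$ exists. Let $P$ be the projection onto its orbitals, $Q=1-P$, and $\rho$ the density of $P$. Let $X$ be the operator with kernel $P(x,y)/|x-y|$, and put $\varphi=Z/|x|-\rho*|x|^{-1}$. Also by [LS1], the orbitals can be chosen as eigenfunctions for the $Z$ lowest eigenvalues of $-\Delta-\varphi-X$. Let $\mu\le0$ be the largest of these eigenvalues, and set
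$$V=\varphi+\mu,\qquad h=-\Delta-V-X,\qquad S_\lambda=\mathbf 1(|h|\le\lambda).$$
Then $h$ has domain $H^2$, commutes with $P$, and satisfies $hP\le0\le hQ$.

The scales are
$$\ell(x)=\min\{1,\max\{|x|,Z^{-1}\}\},\qquad f=\min\{(Z/\ell)^{1/2},\ell^{-2}\},\qquad \theta=(f\ell^2)^{-1/6}.$$
They vary by bounded factors on each ball $B(x,\ell(x)/2)$, and
$$1\le f\le Z,\qquad f\ell\ge1,\qquad f\ell^2\le1,\qquad \int_{|x|\le1}\theta^2f^3\le CZ. \tag{1}$$

**Theorem 3 (Local density of states).** *There is $r_0\in(0,1)$ such that the following holds for large $Z$. Let $|x|\le r_0/2$, and evaluate $\ell,f,\theta$ at $x$. If $f^{3/2}\le\lambda\le8f^2$ and $u\in\operatorname{Ran}S_\lambda$ is normalised, then*
$$|u(x)|^2\le C\theta f\lambda,\qquad \int_{B(x,r)}|u|^2\le C\theta\,\frac{r\lambda}f\quad(0<r\le\ell/8). \tag{2}$$
*If $\lambda\ge f/\ell$, then $\theta$ may be replaced by $1$.*

The first bound also holds for the density of $S_\lambda$, which is at most $2\sup_u|u(x)|^2$. Theorem 3 is proved in Section 5.

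## 2. Preliminaries

### 2.1. Analytic tools

Constants $c,C>0$ are independent of $Z$ and may change from line to line. Throughout, $Z$ is large. For operators, $\|\cdot\|_1$ and $\|\cdot\|_2$ are the trace and Hilbert–Schmidt norms, and $\rho[T]$ is the density of $T$. Kernels are $2\times2$ matrices with the Hilbert–Schmidt norm. Thus $\int|P(x,y)|^2dy=\rho(x)$.

We use the Lieb–Thirring inequality [LT], $\operatorname{Tr}(-\Delta\gamma)\ge c\int\rho[\gamma]^{5/3}$ for $0\le\gamma\le1$, and the IMS formula
$$\|\nabla(\zeta u)\|^2=\operatorname{Re}\langle\zeta^2u,-\Delta u\rangle+\||\nabla\zeta|u\|^2 . \tag{3}$$

We also use the subsolution estimate [HL, Theorem 4.1]. If $0\le v\in H^1(B(0,\frac14))$ satisfies $-\Delta v\le Wv+G$, then
$$\sup_{B(0,1/8)}v\le C\big(\|v\|_{L^2}+\|G\|_{L^2}\big), \tag{4}$$
where the norms are taken on $B(0,\frac14)$ and $C$ depends only on a bound for $\|W\|_{L^2}$.

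Let $w\in H^2$ have compact support, let $G=(-\Delta-V)w$, and let $a$ be smooth and real. Integration by parts gives the multiplier identity
$$\int\Big(2\overline{\nabla w}\cdot(\nabla^2a)\nabla w-\tfrac12(\Delta^2a)|w|^2+\nabla a\cdot\nabla V|w|^2\Big)=\operatorname{Re}\langle 2\nabla a\cdot\nabla w+(\Delta a)w,G\rangle. \tag{5}$$

Fix a non-zero radial $\chi_0\in C_0^\infty(B(0,1))$ with $0\le\chi_0\le1$. For $\alpha=(z,r)\in\mathbb R^3\times(0,\infty)$ put $\chi_\alpha(x)=\chi_0((x-z)/r)$. Scaling and Euclidean invariance give the Fefferman–de la Llave formula
$$\frac1{|x-y|}=2\int\chi_\alpha(x)\chi_\alpha(y)\,d\alpha,\qquad d\alpha=c_0r^{-5}\,dr\,dz, \tag{6}$$
with a suitable $c_0>0$.

For an operator $b$ on $\mathfrak H$ we write $\hat b=\sum_{i=1}^Zb_i$. The map $b\mapsto\hat b$ preserves commutators.

**Lemma 4 (One-body operators).** *Let $\Psi$ be normalised with one-particle density matrix $\gamma$, and let $b$ be Hilbert–Schmidt. Then*
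$$\|\hat b^*\Psi\|\le\|\hat b\Psi\|+\|b\|_2,\qquad \|\hat b\Psi\|\le\|b\gamma^{1/2}\|_1 .$$
*If $b=\Pi bG$ for projections with $\Pi G=0$, then also $\|\hat b\Psi\|\le\|(1-\gamma)^{1/2}b\|_1$.*

The proof is in Appendix A.

### 2.2. Hartree–Fock theory

The Thomas–Fermi potential $\varphi^{\rm TF}$ of the neutral atom lies between two positive multiples of $\min\{Z|x|^{-1},|x|^{-4}\}$; see [LS2]. We need the following result of Solovej [S, Theorem 1.4].

**Theorem 5 (Potential estimate).** *There are universal $C,\varepsilon_0>0$ such that $|\varphi(x)-\varphi^{\rm TF}(x)|\le C|x|^{-4+\varepsilon_0}+C$ for all $x\neq0$.*

Its consequences below are proved in Appendix A.

**Lemma 6 (Estimates on the mean field).**

*(a) We have $\rho\le Cf^3$. For $r\le1$, $\int_{B(z,r)}\rho\le C(Zr)^{3/2}$ and $\int_{|x|>r}\rho\le Cr^{-3}$.*

*(b) For $u\in\operatorname{Ran}P$ and $j=1,2$, $\int|u(y)|^2|x-y|^{-j}dy\le Cf(x)^j\|u\|^2$.*

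*(c) We have $\|\mathbf 1_{B(x,\ell(x)/2)}X\|\le Cf(x)$ and $\|X\|\le CZ$.*

*(d) The function $\psi=V-Z/|x|$ satisfies $|\psi|\le CZ^{4/3}$ everywhere, and $|x||\nabla\psi|\le CZ^{4/3}$ for $|x|\le2Z^{-1/3}$.*

*(e) There is $r_0\in(0,1)$ such that $cf^2\le V\le Cf^2$ and $|\nabla V|\le Cf^2/\ell$ for $Z^{-1}\le|x|\le r_0$.*

For real $g\in C_0^\infty$ put $p_g=QgP$ and define
$$\sigma(g)=\|p_g\|_2^2=\frac12\iint|P(x,y)|^2(g(x)-g(y))^2, \tag{7}$$
$$m(g)=\operatorname{Tr}p_g^*(hp_g-p_gh)=\int\rho|\nabla g|^2+\frac12\iint|P(x,y)|^2\frac{(g(x)-g(y))^2}{|x-y|}. \tag{8}$$
The sum rule (8) follows from $m(g)=\operatorname{Tr}(ghgP)-\operatorname{Tr}(g^2hP)$ and (3). We write $\sigma(g,g')$ and $m(g,g')$ for the associated real bilinear forms. Note that $\operatorname{Tr}p_g^*p_{g'}=\operatorname{Tr}(gg'P)-\operatorname{Tr}(gPg'P)$ is real, so it equals $\sigma(g,g')$.

**Lemma 7 (Density fluctuations).** *Let $g$ be supported in $B=B(z,r)$ with $r\le1$, $|g|\le1$ and $|\nabla g|\le C/r$. Then for all $\lambda>0$,*
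$$m(g)\le Cr^{-2}\int_B\rho,\qquad \sigma(g)\le\operatorname{Tr}(g^2PS_\lambda)+\lambda^{-1}m(g). \tag{9}$$
*If $|z|\le r_0/4$ and $r\le\ell(z)/32$, then with $f=f(z)$,*
$$m(g)\le Cf^3r,\qquad \sigma(g)\le Cf^2r^2. \tag{10}$$

*Proof.* For the first bound use $(g(x)-g(y))^2\le Cr^{-1}|x-y|(\mathbf 1_B(x)+\mathbf 1_B(y))$ in (8). For the second, split $P=PS_\lambda+P(1-S_\lambda)$ and use $m(g)\ge\|p_g|h|^{1/2}\|_2^2$.

The bound on $m$ in (10) follows from Lemma 6(a). If $fr\le1$, then $\sigma(g)\le\int_B\rho\le Cf^2r^2$. Otherwise take $\lambda=f/r$ in (9) and apply Theorem 3. ∎

Now let $\Psi$ be any normalised state of finite kinetic energy, with expectation $\langle\cdot\rangle$ and one-particle density matrix $\gamma$. Its excitations and their energy are
$$\delta=Q\gamma Q+P(1-\gamma)P\ge0,\qquad \mathcal K=\operatorname{Tr}h(\gamma-P)=\operatorname{Tr}|h|\delta .$$
Inserting (6) in $H$, $E^{\rm HF}$ and $h$ gives
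$$\langle H\rangle-E^{\rm HF}=\mathcal K+\int\mathcal C(\chi_\alpha)\,d\alpha, \tag{11}$$
where
$$\mathcal C(\chi)=\Big\langle\sum_{i\ne j}\chi(x_i)\chi(x_j)\Big\rangle+(\operatorname{Tr}\chi P)^2-\operatorname{Tr}(\chi P\chi P)+2\operatorname{Tr}(\chi P\chi\gamma)-2\operatorname{Tr}(\chi P)\operatorname{Tr}(\chi\gamma). \tag{12}$$
Equivalently,
$$\mathcal C(\chi)=\langle(\hat\chi-\operatorname{Tr}\chi P)^2\rangle-\mathcal L(\chi),\qquad \mathcal L(\chi)=\sigma(\chi)+\operatorname{Tr}[\chi(Q-P)\chi(\gamma-P)]. \tag{13}$$

The next theorem is proved in Section 4.

**Theorem 8 (Local correlation inequality).** *Given $\Psi$, there are functions $e_\lambda\ge0$, $\lambda\in2^{\mathbb Z}$, with $\sum_\lambda\int e_\lambda\le8\mathcal K$, such that the following holds for every $\chi=\chi_{(z,r)}$, with $B=B(z,r)$.*

*(a) $\mathcal C(\chi)\ge-2\operatorname{Tr}(\chi P)\operatorname{Tr}(\chi\gamma)$ and $\mathcal C(\chi)\ge-\operatorname{Tr}\chi^2(\gamma+P)$.*

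*(b) For every $\omega\in2^{\mathbb Z}$,*
$$\mathcal C(\chi)\ge-C\Big(\sigma(\chi)+\operatorname{Tr}(\chi^2S_\omega)+\omega^{-1}\int_Be_\omega\Big).$$

*(c) Let $|z|\le r_0/4$, evaluate $\ell,f,\theta$ at $z$, and let $r\le\ell/32$. For every $A\ge1$,*
$$\mathcal C(\chi)\ge-CA\theta^2f^3r^4-Cr\sum_\lambda W_\lambda\int\kappa\,e_\lambda, \tag{14}$$
*where, with $w(t)=\min\{t^{1/2},t^{-1}\}$,*
$$W_\lambda=\frac1{rf^{3/2}}+\frac r\ell+\frac{w(\lambda r/f)}A,\qquad \kappa(x)=\mathbf 1_B(x)+\frac{r^3}{(r+|x-z|)^2}. \tag{15}$$
*The constants are independent of $\Psi$ and $A$.*

## 3. Proof of the bounds on the atomic ground state energy

*Proof of Theorem 1* (**Lower bound on $E(Z)$**). Let $A\ge\max\{32,4/r_0\}$ be a constant to be chosen, let $Z\ge A^3$, and put $e=\sum_\lambda e_\lambda$. Below, $C$ is independent of $A$. We split the integral in (11) into four regions.

**Region 1: $r\ge1/(2A^2)$.** By the second bound in Theorem 8(a), this region contributes at least $-CA^2Z$.

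In the remaining regions $r<1/(2A^2)$.

**Region 2: $r>\ell(z)/A$.** Put $a=2Ar\in(1/Z,1/A)$. Then $B\subset\{|x|\le a\}$. Let $f_a$ be the value of $f$ at $|x|=a$, and choose a dyadic $\omega\in[f_a/a,2f_a/a)$.

On $B$ we have $\omega\le2f/\ell$. Theorem 3 therefore gives $\rho[S_\omega]\le Cf^2/\ell\le CZ|x|^{-2}$, and so $\operatorname{Tr}\chi^2S_\omega\le CZa$. Moreover,
$$\int_B\rho\le C\min\{(Za)^{3/2},Z\}=CZf_aa^2,$$
and (9) gives $\sigma(\chi)\le CA^2Za$. For fixed $r$, the centres $z$ fill a volume at most $Ca^3$. By Theorem 8(b), the contribution is at least
$$-CA^6Z\ln Z-CA\int_{1/Z}^{1/A}\frac{da}{af_a}\int e\ \ge\ -CA^6Z\ln Z-\frac CA\mathcal K .$$

**Region 3: $r\le\ell(z)/A$ and $r\le Af(z)^{-3/2}$.** Here $\operatorname{Tr}\chi P\le Cf(z)^3r^3$. By the first bound in Theorem 8(a), the contribution is at least
$$-C\int\rho[\gamma](x)f(x)^3\int_0^{CAf(x)^{-3/2}}r\,dr\,dx\ge-CA^2Z .$$

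**Region 4: $Af(z)^{-3/2}<r\le\ell(z)/A$.** Here $\ell^{-2}\ge f^{3/2}\ell>A^2$. Thus $|z|<1/A$ and (14) applies. Since $Z^{-3/2}\le r\le1$, its first term contributes at least $-CAZ\ln Z$, by (1).

For fixed $z$ and $\lambda$, the integral of $W_\lambda\,dr/r$ over this region is at most $C/A$. It follows that
$$\int_{\text{Region 4}}rW_\lambda\,\kappa(x)\,d\alpha\le\frac CA\qquad\text{for all }x,\lambda .$$
Indeed, for the first part of $\kappa$ we use that $\ell$ and $f$ at $z$ are comparable to their values at $x\in B$. For the second part we use $\int_{|z|\le1}|x-z|^{-2}dz\le C$. Hence the second term of (14) contributes at least $-C\mathcal K/A$.

We add the four contributions and fix $A$ large. This gives, for every $\Psi$,
$$\langle H\rangle\ge E^{\rm HF}+\tfrac12\operatorname{Tr}h(\gamma-P)-CZ\ln Z. \tag{16}$$
Since $\operatorname{Tr}h(\gamma-P)\ge0$, the lower bound follows. ∎

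*Proof of Theorem 1* (**Upper bound on $E(Z)$**). Since $H-E\ge0$, the Cauchy–Schwarz inequality gives
$$|\langle\Phi,H\Xi\rangle|^2\le(E^{\rm HF}-E)\,\langle\Xi,(H-E)\Xi\rangle\qquad\text{for }\Xi\perp\Phi. \tag{17}$$

Put $k=Z^{2/3}$, and let $r$ run over the dyadic numbers in $[K_1/k,Z^{-13/21}]$. Here $K_1$ is a large constant. The number of these scales is of order $\ln Z$.

For each $r$ choose a maximal $3r$-separated set of centres $z$ in $\{Z^{-1/3}\le|z|\le2Z^{-1/3}\}$. Their number is of order $Z^{-1}r^{-3}$. Let $\mathcal G_r$ consist of the functions $g(x)=g_0((x-z)/r)$, where
$$g_0(x)=\zeta(x)\cos(Kx_1).$$
Here $\zeta\in C_0^\infty(B(0,1))$ takes values in $[0,1]$ and equals $1$ on $B(0,\frac12)$, and $K\in8\pi\mathbb N$ is fixed in Step 1. We take
$$\Xi=k^{-1}\sum_r\sum_{g\in\mathcal G_r}\hat p_g^{\,2}\Phi .$$

**Step 1: $\sigma(g)\ge ck^2r^2$ for $g\in\mathcal G_r$.** Choose a smooth, real, normalised $\xi$ supported in $[-\frac14,\frac14]^3$ such that $\sum_{n\in\mathbb Z^3}\xi(x+n/4)^2$ is constant. With a fixed spin, the functions
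$$u_q(x)=r^{-3/2}\xi((x-z)/r)\,e^{iq\cdot(x-z)/r},\qquad q\in8\pi\mathbb Z^3,$$
are orthonormal. Put $L=rV(z)^{1/2}$, which is of order $kr$. For $|q|\le2L$, Lemma 6(c),(e) and $r\le Z^{-1/2}$ give
$$\|(r^2h-q^2+L^2)u_q\|\le C(L+r^3Z^{5/3}+r^2k)\le CL, \tag{18}$$
with $C$ independent of $K$.

For each $q_\perp\in8\pi\mathbb Z^2$ with $|q_\perp|\le L/2$, choose $q=(q_1,q_\perp)$ with $q_1+K/2$ within $4\pi$ of $(L^2-q_\perp^2)^{1/2}$. Put $q'=(q_1+K,q_\perp)$. If $K\ge16\pi$ and $L\ge2K$, then
$$q^2-L^2\le-KL/4,\qquad q'^2-L^2\ge KL/4 .$$
By (18), $\|Qu_q\|+\|Pu_{q'}\|\le C/K$. Since $\langle u_{q'},gu_q\rangle=\frac12$, we can fix $K$ so that $\|p_gu_q\|\ge\frac14$. There are at least $cL^2$ such $q$. This proves the claim, provided $K_1$ is large enough that $L\ge2K$.

**Step 2: The matrix element.** For $p=p_g$, the Slater–Condon rule reads
$$\langle\Phi,H\hat p^2\Phi\rangle=\iint\frac{\rho[p](x)\rho[p](y)-\operatorname{tr}p(x,y)p(y,x)}{|x-y|}. \tag{19}$$
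The function $\rho[p]=g\rho-\rho[PgP]$ is real, and $\int g\,\rho[p]=\sigma(g)$. By Cauchy–Schwarz in Fourier space, the first term of (19) is at least $4\pi\sigma(g)^2/\|\nabla g\|^2\ge ck^4r^3$. Its sum over $\mathcal G_r$ is at least $cZ^{5/3}$.

The rows of $p$ are conjugates of elements of $\operatorname{Ran}P$. By Lemma 6(b), the second term has modulus at most
$$\iint\frac{|p(x,y)|^2}{|x-y|}\le C\int f\,\rho[pp^*].$$
Since $p=[g,P]P$ and the $g\in\mathcal G_r$ have disjoint supports, $\sum_{g\in\mathcal G_r}\rho[p_gp_g^*]\le4\rho$. We use this bound for $|x|\le\varepsilon Z^{-1/3}$. Elsewhere we use $f\le\varepsilon^{-1/2}k$ and (10). The sum of the second terms over $\mathcal G_r$ then has modulus at most
$$CZ^{5/3}\big(\varepsilon+\varepsilon^{-1/2}(kr)^{-1}\big).$$
We choose first $\varepsilon$ small and then $K_1$ large. Summing over $r$ gives
$$\operatorname{Re}\langle\Phi,H\Xi\rangle\ge cZ\ln Z. \tag{20}$$

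**Step 3: Norm and excitation energy.** The map $p\otimes p'\mapsto\hat p\hat p'\Phi$, defined for Hilbert–Schmidt operators from $\operatorname{Ran}P$ to $\operatorname{Ran}Q$, has norm at most $2$. Indeed, in orthonormal bases each doubly excited determinant arises from four basis tensors. The map intertwines $[h,\cdot]\otimes1+1\otimes[h,\cdot]$ with $\hat h-\operatorname{Tr}hP$, hence also their square roots. Therefore
$$\|\Xi\|^2\le4k^{-2}\sum_{g,g'}\sigma(g,g')^2,\qquad \langle\Xi,(\hat h-\operatorname{Tr}hP)\Xi\rangle\le8k^{-2}\sum_{g,g'}\sigma(g,g')m(g,g').$$

For functions with disjoint supports, (7) gives $\sigma(\sum c_gg)\le2\sum c_g^2\sigma(g)$, and (8) gives the same for $m$. By (10) and Cauchy–Schwarz, the matrices of $\sigma$ and $m$ on $\mathcal G_r\times\mathcal G_{r'}$ thus have norms at most $Ck^2rr'$ and $Ck^3(rr')^{1/2}$. For $r\le r'$ their ranks are at most $CZ^{-1}r'^{-3}$. Hence
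$$\|\Xi\|^2\le CZ^{1/3}\sum_{r\le r'}\frac{r^2}{r'}\le CZ^{-2/7},\qquad \langle\Xi,(\hat h-\operatorname{Tr}hP)\Xi\rangle\le CZ\sum_{r\le r'}\Big(\frac r{r'}\Big)^{3/2}\le CZ\ln Z. \tag{21}$$

**Step 4: The remaining interaction.** We apply (11) to $\Psi=\Xi/\|\Xi\|$. This state has exactly two particles in $\operatorname{Ran}Q$ and two holes in $\operatorname{Ran}P$, so $\gamma$ commutes with $P$.

Put $b=P\chi Q$, $D_+=\widehat{Q\chi Q}$ and $D_-=\operatorname{Tr}\chi P-\widehat{P\chi P}$. Expanding (13) gives
$$\mathcal C(\chi)=2\|\hat b\Psi\|^2+\langle(D_+-D_-)^2\rangle-\operatorname{Tr}\big[\big((Q\chi Q)^2+(P\chi P)^2\big)\delta\big].$$
The operators $D_\pm$ are non-negative and commute, so we may drop their product for an upper bound. The last two terms then integrate to the Coulomb repulsion of the two particles plus that of the two holes. Now $|x|^{-1}\le Z-\Delta/(4Z)$, and $-\Delta\le2|h|+CZ^2$ by Lemma 6(c),(d). Hence these repulsions are at most $C(Z+\mathcal K)$.

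By Lemma 4,
$$\|\hat b\Psi\|^2\le\min\{\operatorname{Tr}(\chi P)\operatorname{Tr}(\chi Q\gamma Q),\ 2\sigma(\chi)\}.$$
Put $r_1=Z^{-3/7}$. In $\int\|\hat b\Psi\|^2d\alpha$, the radii $r\le r_1$ contribute at most $CZ^{3/2}r_1^{1/2}$ by Lemma 6(a). The radii $r\ge1$ contribute at most $CZ$. By (9) with $\lambda=Z$, the others contribute at most
$$C\big(r_1^{-1}\operatorname{Tr}PS_Z+r_1^{-3}\big).$$

For $|x|\le Z^{-1/4}$, Theorem 3 gives $\rho[S_Z]\le C(fZ+f^2/\ell)$. Together with Lemma 6(a) outside this ball, this yields $\operatorname{Tr}PS_Z\le CZ^{3/4}$. Thus $\int\|\hat b\Psi\|^2d\alpha\le CZ^{9/7}$, and
$$\langle H\rangle-E^{\rm HF}\le C\mathcal K+CZ^{9/7}.$$

By (21) and the lower bound on $E$ already proved, $\langle\Xi,(H-E)\Xi\rangle\le CZ\ln Z$. Inserting this and (20) in (17) completes the proof. ∎

## 4. The local correlation inequality

We first isolate the algebraic part of Theorem 8. Fix dyadic numbers $\omega\le\Omega$. Put
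$$\Pi_0=S=S_\omega,\qquad \Pi_\pm=\mathbf 1(\pm h>\omega),\qquad \chi_{ij}=\Pi_i\chi\Pi_j,\qquad \delta_\omega=\Pi_+\gamma\Pi_++\Pi_-(1-\gamma)\Pi_- .$$
The part of $\chi$ that lowers the energy across these three blocks is
$$b=\chi_{0+}+\chi_{-+}+\chi_{-0}.$$
It is Hilbert–Schmidt, because $\mathbf 1(h\le\omega)$ maps $\mathfrak H$ boundedly into $H^2$.

We decompose $b$ according to the larger of the two energies involved. For dyadic $\omega\le\lambda<\Omega$ let $\Pi^\pm_\lambda=\mathbf 1(\lambda<\pm h\le2\lambda)$, and let $\Pi^\pm_\Omega=\mathbf 1(\pm h>\Omega)$. Subscripts $\le\lambda$ and $<\lambda$ denote partial sums. Put $F_\lambda=S+\Pi^-_{\le\lambda}$ and $G_\lambda=S+\Pi^+_{<\lambda}$. Then
$$b=\sum_{\lambda}b_\lambda,\qquad b_\lambda=F_\lambda\chi\Pi_\lambda^++\Pi^-_\lambda\chi G_\lambda ,$$
and the summands are orthogonal in the Hilbert–Schmidt class. By Lemma 4,
$$\|\hat b_\lambda\Psi\|\le n_\lambda:=\|F_\lambda\chi\Pi^+_\lambda\gamma^{1/2}\|_1+\|G_\lambda\chi\Pi^-_\lambda(1-\gamma)^{1/2}\|_1 .$$

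**Lemma 9 (Completing the square).**
$$\mathcal C(\chi)\ge-C\Big[\|\chi_{00}\|_2^2+\operatorname{Tr}\chi^2\delta_\omega+\Big(\sum_\lambda n_\lambda\Big)^2+\sum_\lambda n_\lambda\|b_{\le\lambda}\|_2\Big].$$

*Proof.* We begin with two bounds that will be used twice. If $R=SRS$ is bounded, then
$$|\operatorname{Tr}(\Pi^-_{\le\lambda}\chi R\chi\Pi^+_\lambda\gamma)|,\quad |\operatorname{Tr}(\Pi^-_\lambda\chi R\chi\Pi^+_{<\lambda}\gamma)|\ \le\ \|R\|\,n_\lambda\|b_{\le\lambda}\|_2 . \tag{22}$$
Both follow from Cauchy–Schwarz. In the second trace we first replace $\gamma$ by $\gamma-1$, which is allowed since $\Pi_+\Pi_-=0$. The first bound also holds with $\Pi^-_{<\lambda}$.

Put $d=\chi_{++}+\chi_{00}+\chi_{--}$ and $Y=\hat d-\operatorname{Tr}\chi P$. Then $\hat\chi-\operatorname{Tr}\chi P=Y+\hat b+\hat b^*$, and
$$(Y+\hat b+\hat b^*)^2=(Y+2\hat b)^*(Y+2\hat b)-2\hat b^*\hat b+\hat b^2+\hat b^{*2}+\hat M,$$
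where $M=[b,b^*]+[b,d]+[d,b^*]$. Dropping the square, we obtain from (13)
$$\mathcal C(\chi)\ge-2\Big(\sum n_\lambda\Big)^2-2|\langle\hat b^2\rangle|-\big(\mathcal L(\chi)-\operatorname{Tr}M\gamma\big). \tag{23}$$

For the middle term we write
$$\hat b^2=\sum_\lambda\Big((2\hat b_{<\lambda}+\hat b_\lambda)\hat b_\lambda+[\hat b_\lambda,\hat b_{<\lambda}]\Big).$$
By Lemma 4, the expectation of the first summand has modulus at most $2n_\lambda(\sum_{\lambda'}n_{\lambda'}+\|b_{\le\lambda}\|_2)$. The second is covered by (22), because
$$[b_\lambda,b_{<\lambda}]=\Pi^-_\lambda\chi S\chi\Pi^+_{<\lambda}-\Pi^-_{<\lambda}\chi S\chi\Pi^+_\lambda .$$

It remains to bound the last term of (23). Identify the indices $-,0,+$ with $-1,0,1$. Then
$$M=\sum_{i,l,j}\epsilon_{ilj}\,\chi_{il}\chi_{lj},\qquad \epsilon_{ilj}=\operatorname{sgn}\big(\operatorname{sgn}(l-i)+\operatorname{sgn}(l-j)\big).$$
From this formula we read off
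$$\sigma(\chi)-\operatorname{Tr}MP=\|P\chi_{00}Q\|_2^2,\qquad \chi(Q-P)\chi-M=\chi_{++}^2-\chi_{--}^2+\sum_{i,j}\chi_{i0}R_{ij}\chi_{0j},$$
where $R_{ij}=(Q-P-\epsilon_{i0j})S$ has norm at most $2$. Therefore
$$\mathcal L(\chi)-\operatorname{Tr}M\gamma\le\|\chi_{00}\|_2^2+\operatorname{Tr}\chi^2\delta_\omega+\sum_{i,j}\big|\operatorname{Tr}[\chi_{i0}R_{ij}\chi_{0j}(\gamma-P)]\big| .$$

We estimate the nine terms of the sum.

- The term $(0,0)$ is at most $2\|\chi_{00}\|_2^2$.
- The terms $(+,+)$ and $(-,-)$ are at most $2\operatorname{Tr}\chi^2\delta_\omega$.
- The four terms with exactly one index $0$ are at most $2\|\chi_{00}\|_2(\operatorname{Tr}\chi^2\delta_\omega)^{1/2}$. Here we use $S(\gamma-P)\Pi_+=S\gamma\Pi_+$ and $S(\gamma-P)\Pi_-=-S(1-\gamma)\Pi_-$.
- The term $(-,+)$ is a sum over $\lambda$ of the traces in (22), and the term $(+,-)$ is its complex conjugate. ∎

*Proof of Theorem 8.* For $\lambda\in2^{\mathbb Z}$ put $U_s=e^{-s(|h|-\lambda)}$ and
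$$e_\lambda=\lambda\sum_\Pi\Big(\rho[\Pi\delta\Pi]+\frac\lambda2\int_0^\infty e^{-s\lambda/2}\rho[U_s\Pi\delta\Pi U_s]\,ds\Big).$$
The sum runs over the four projections $\mathbf 1(\pm h>\lambda)$ and $\mathbf 1(\lambda<\pm h\le2\lambda)$. Since $\|U_s\Pi\|\le1$, we have $\int e_\lambda\le4\lambda\operatorname{Tr}[\delta\,\mathbf 1(|h|>\lambda)]$. Hence $\sum\int e_\lambda\le8\mathcal K$. Also
$$\operatorname{Tr}\chi^2\delta_\omega\le\omega^{-1}\int_Be_\omega . \tag{24}$$

**Step 1: Parts (a) and (b).** The first bound in (a) follows from (12), since $\operatorname{Tr}(\chi P\chi P)\le(\operatorname{Tr}\chi P)^2$. The second follows from $\mathcal C\ge-\mathcal L$ and
$$\mathcal L(\chi)=\operatorname{Tr}\chi^2\gamma-2\operatorname{Tr}(\chi P\chi\gamma)+\operatorname{Tr}(\chi P\chi P).$$

For (b), split $\gamma-P$ in (13) into blocks with respect to $P$. The diagonal blocks contribute at most $\operatorname{Tr}\chi^2\delta$. The others contribute
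$$2\operatorname{Re}\operatorname{Tr}(Q\chi Q\chi P\gamma)+2\operatorname{Re}\operatorname{Tr}(Q\chi P\chi P(1-\gamma))\le2\sigma(\chi)+\operatorname{Tr}\chi^2\delta .$$
Now use $\delta\le2S+2\delta_\omega$ and (24).

**Step 2: Hilbert–Schmidt norms.** For (c) choose dyadic $\omega\in[f^{3/2},2f^{3/2})$ and $\Omega\in[f^2,2f^2)$. Put $t_\lambda=\lambda r/f$, and note that $t_\omega\le1$ by (1).

Let $T$ be $F_\lambda$ or $G_\lambda$. Then $T\le S_{\min\{2\lambda,\Omega\}}$, except for $F_\Omega$, which is at most $P+S$. Theorem 3, the monotonicity of $S_\lambda$ in $\lambda$, and Lemma 6(a) give
$$\rho[T]\le C\theta f\lambda\qquad\text{on }B(z,2r). \tag{25}$$
Using both bounds in (2), we find
$$\|\chi_{00}\|_2^2\le\|S\chi S\|\operatorname{Tr}(\chi S)\le C\theta^2\omega^2r^4\le C\theta^2f^3r^4. \tag{26}$$

By (25), $\|b_{\le\lambda}\|_2^2\le C\theta f\lambda r^3$. By (10), $\|b\|_2^2\le\sigma(\chi)+\operatorname{Tr}\chi^2S\le C\theta f^2r^2$. Thus
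$$\|b_{\le\lambda}\|_2^2\le C\theta f^2r^2\min\{1,t_\lambda\}. \tag{27}$$

**Step 3: Trace norms.** We claim that
$$n_\lambda^2\le C\theta fr^3\min\{1,t_\lambda^{-2}\}\int\kappa\,e_\lambda . \tag{28}$$
For $t_\lambda\le1$ this follows from (25) and
$$\|F_\lambda\chi\Pi_\lambda^+\gamma^{1/2}\|_1\le\|F_\lambda\chi\|_2\,\|\mathbf 1_B\Pi_\lambda^+\gamma^{1/2}\|_2,$$
together with the same bound for the other term of $n_\lambda$.

Let $t_\lambda>1$. Then $\lambda\ge2\omega$, $fr\ge\frac12$ and $f\ell\ge16$. In particular $B(z,2r)$ avoids $\{|x|\le Z^{-1}\}$. We first show that
$$\|\kappa^{-1/2}[h,\chi]T\|_2^2\le C\theta f^3r\lambda . \tag{29}$$

Let $\zeta$ be a cut-off equal to $1$ on $B$ and supported in $B(z,2r)$, with $|\nabla\zeta|\le C/r$. Sum (3) over an orthonormal basis of $\operatorname{Ran}T$, writing $-\Delta=h+V+X$. We have $hT\le\lambda T$ and $V\le Cf^2$ on the support of $\zeta$. Also $\|\zeta X\|_2^2\le Cf^5r^3$ by Lemma 6(a),(b). With (25) this gives
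$$\|\mathbf 1_B\nabla T\|_2^2\le C\theta f^3\lambda r^3+\|\zeta T\|_2\|\zeta X\|_2\le C\theta f^3\lambda r^3 .$$
This proves (29) for the part $[\Delta,\chi]$, which is supported in $B$.

For the exchange part we use
$$\frac{|\chi(x)-\chi(y)|}{|x-y|}\le C\,\frac{\mathbf 1_B(x)+\mathbf 1_B(y)}{r+|x-z|}.$$
It gives $\|\kappa^{-1/2}[X,\chi]\|_2^2\le Cr^{-3}\int_B\rho\le Cf^3$. Since $r\lambda\ge1$, (29) follows.

Next we use the separation of the energies:
$$F_\lambda\chi\Pi^+_\lambda=\int_0^\infty e^{sh}F_\lambda[\chi,h]e^{-sh}\Pi_\lambda^+\,ds .$$
Here $\|e^{sh}F_\lambda\|\le e^{s\lambda/2}$ and $e^{-sh}\Pi_\lambda^+=e^{-s\lambda}U_s\Pi^+_\lambda$. By (29) and Cauchy–Schwarz in $s$,
$$\|F_\lambda\chi\Pi^+_\lambda\gamma^{1/2}\|_1^2\le C\theta f^3r\lambda\Big(\int_0^\infty e^{-s\lambda/2}\|\kappa^{1/2}U_s\Pi_\lambda^+\gamma^{1/2}\|_2\,ds\Big)^2\le C\theta f^3r\lambda^{-2}\int\kappa\,e_\lambda .$$
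The other term of $n_\lambda$ is treated in the same way, with $-h$ and $1-\gamma$ in place of $h$ and $\gamma$. This proves (28).

**Step 4: Conclusion.** By (27), (28) and $\sum_\lambda w(t_\lambda)\le C$,
$$\sum_\lambda n_\lambda\|b_{\le\lambda}\|_2\le C\theta f^{3/2}r^{5/2}\sum_\lambda w(t_\lambda)\Big(\int\kappa e_\lambda\Big)^{1/2}\le CA\theta^2f^3r^4+\frac rA\sum_\lambda w(t_\lambda)\int\kappa e_\lambda .$$
Moreover, $\sum_{\lambda\ge\omega}\min\{1,t_\lambda^{-2}\}\le C/t_\omega\le C/(f^{1/2}r)$, and $\theta f^{1/2}\le1/\ell$ by (1). So (28) and Cauchy–Schwarz give
$$\Big(\sum_\lambda n_\lambda\Big)^2\le C\,\frac{r^2}\ell\sum_\lambda\int\kappa e_\lambda .$$
Inserting these two bounds, (24) and (26) in Lemma 9 proves (14). ∎

## 5. Local semi-classical estimates

We now prove Theorem 3. On a ball of radius $\ell$, a Morawetz estimate of the type in [PV] resolves energies down to $f/\ell$. Near the nucleus we need the smaller window $f^{3/2}$. The gain comes from the fact that states near the Fermi level are not trapped there.

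**Lemma 10 (Virial estimate).** *Let $Z^{-1}\le s\le Z^{-1/3}$ and $\lambda=Z^{1/2}s^{-3/2}$. Every normalised $u\in\operatorname{Ran}S_\lambda$ satisfies*
$$\int_{|x|\le s}\frac{|u|^2}{|x|}\le\frac Cs .$$

*Proof.* Put $k^2=Z/s$. Then $ks\ge1$, $k^2\ge Z^{4/3}$ and $\lambda=k/s\ge Z$. By Lemma 6(c), $\|(-\Delta-V)u\|\le Ck/s$. By (3), the norm of $\nabla u$ on $\{s\le|x|\le2s\}$ is at most $Ck$.

Let $w=\zeta u$, where $\zeta$ is a cut-off on scale $s$, equal to $1$ for $|x|\le s$ and to $0$ for $|x|\ge2s$. Then $G=(-\Delta-V)w$ satisfies $\|G\|\le Ck/s$. Testing with $w$ and using Lemma 6(d), we get
$$\|\nabla w\|^2=Z\int\frac{|w|^2}{|x|}+O(k^2).$$
The identity (5) with $a=|x|^2/2$ gives
$$2\|\nabla w\|^2\le Z\int\frac{|w|^2}{|x|}+Ck^2+Ck\|\nabla w\| .$$
Hence $\|\nabla w\|\le Ck$ and $Z\int|w|^2/|x|\le Ck^2$. ∎

*Proof of Theorem 3.* We take $r_0$ from Lemma 6(e). Put $t=\lambda\ell/f$ and $\nu=\min\{1,t^{1/3}\}$. Let $F=(-\Delta-V)u$ and $B_0=B(x,\ell/2)$. Then
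$$\|F\|_{L^2(B_0)}\le C\lambda,\qquad \|u\|_{L^2(B_0)}\le C\nu. \tag{30}$$
The first bound follows from Lemma 6(c). The second is trivial unless $t\le1/3$. In that case $f\ell^2\le t^2<1$, so $\ell<Z^{-1/3}$ and $\lambda\ge Z$. Lemma 10 applies with $s=\ell t^{-2/3}\ge2\ell$ and gives $\int_{|y|\le2\ell}|u|^2\le C\ell/s=C\nu^2$.

Put $J=f\lambda+f^2\nu^2/\ell=f\lambda(1+\nu^2/t)$. Since $t\ge(f\ell^2)^{1/2}$, we have $J\le2\theta f\lambda$. If $t\ge1$, then $J\le2f\lambda$. It therefore suffices to show
$$|u(x)|^2\le CJ,\qquad \int_{B(x,r)}|u|^2\le CrJ/f^2. \tag{31}$$
We shall use that $\lambda\le8f^2\nu$.

If $|x|<2/Z$, then $f$ and $\ell^{-1}$ are of order $Z$. Kato's inequality gives $-\Delta|u|\le Z|y|^{-1}|u|+|F|$. We rescale by $\ell$ and apply (4). This gives $|u|^2\le C\ell^{-3}\nu^2\le CJ$ on $B(x,\ell/8)$, which implies (31).

Let $|x|\ge2/Z$, so that Lemma 6(e) holds on $B_0$. By (3) and (30), the norm of $\nabla u$ on $B(x,\ell/3)$ is at most $Cf\nu$. Let $w=\zeta u$, with a cut-off equal to $1$ on $B(x,\ell/4)$ and supported in $B(x,\ell/3)$. Then
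$$\|\nabla w\|\le Cf\nu,\qquad \|(-\Delta-V)w\|\le C(\lambda+f\nu/\ell).$$

We use (5) with $a(y)=(|y-x|^2+r^2)^{1/2}$. This function satisfies
$$|\nabla a|\le1,\qquad 0\le\Delta a\le3/|y-x|,\qquad \nabla^2a\ge r^2a^{-3},\qquad -\Delta^2a=15r^4a^{-7}.$$
With Hardy's inequality we obtain, for $r\le\ell/8$,
$$\int_{B(x,2r)}\big(r^{-1}|\nabla u|^2+r^{-3}|u|^2\big)\le CJ. \tag{32}$$
Letting $r\to0$ gives the first bound in (31). For $r\le1/f$, (32) also gives the second.

For $r>1/f$, use (3) with a cut-off $\zeta_r$ equal to $1$ on $B(x,r)$ and supported in $B(x,2r)$. Since $V\ge cf^2$, (30) and (32) give
$$cf^2\|\zeta_ru\|^2\le CrJ+C\lambda\|\zeta_ru\| .$$
Thus $\|\zeta_ru\|^2\le CrJ/f^2+C\lambda^2/f^4\le CrJ/f^2$. ∎

## Appendix A. Various proofs

*Proof of Lemma 4* (**One-body operators**). The first bound follows from
$$\|\hat b^*\Psi\|^2=\|\hat b\Psi\|^2+\operatorname{Tr}([b,b^*]\gamma)\le\|\hat b\Psi\|^2+\|b\|_2^2 .$$

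Let $a^*,a$ be the fermionic creation and annihilation operators. For any orthonormal basis $(v_n)$ we have $\hat b=\sum a^*(v_n)a(b^*v_n)$. Hence $\|\hat b\Psi\|\le\sum\|\gamma^{1/2}b^*v_n\|$. For an eigenbasis of $b\gamma b^*$, this sum equals $\|b\gamma^{1/2}\|_1$.

In the last case, let $(v_n)$ be an eigenbasis of $b^*(1-\gamma)b$ in $\operatorname{Ran}G$. Since $bv_n\perp v_n$, we have $\hat b=-\sum a(v_n)a^*(bv_n)$. Now use $\|a^*(v)\Psi\|=\|(1-\gamma)^{1/2}v\|$. ∎

*Proof of Lemma 6* (**Estimates on the mean field**). We have $V\le\varphi\le Z/|x|$. By Theorem 5, $\varphi\le Cf^2$ for $|x|\ge1/Z$.

**Parts (a) and (b).** The orbitals $u_i$ are bounded, so $K=\max\{1,\sup\rho/f^3\}$ is finite. For $u\in\operatorname{Ran}P$ we have $|u(y)|^2\le\rho(y)\|u\|^2$. Splitting the integral at $|x-y|=\frac12K^{-1/3}f(x)^{-1}$ gives
$$\int\frac{|u(y)|^2}{|x-y|^j}\,dy\le C(K^{1/3}f(x))^j\|u\|^2,\qquad j=1,2. \tag{33}$$
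We apply this to the columns of $P$. Since $hP\le0$, the eigenvalue equations give
$$\operatorname{Re}\sum_i\bar u_i(-\Delta u_i)\le(V+CK^{1/3}f)\rho . \tag{34}$$
By Kato's inequality, $-\Delta\sqrt\rho\le(V+CK^{1/3}f)\sqrt\rho$.

Fix $x$, put $k=K^{1/6}f(x)$, and rescale $B(x,1/(2k))$ to $B(0,\frac12)$. The rescaled density $\tilde\rho=k^{-3}\rho(x+\cdot/k)$ is at most $CK^{1/2}$ there. The positive part of the rescaled potential in (34) is bounded in $L^{5/2}$, because the ball can meet $\{|y|<1/Z\}$ only if $k\ge cZ$.

Let $\zeta$ be a cut-off in $B(0,\frac12)$ equal to $1$ on $B(0,\frac14)$. By (3), (34) and the Lieb–Thirring inequality,
$$\|\zeta^2\tilde\rho\|_{L^{5/3}}^{5/3}\le C\|\zeta^2\tilde\rho\|_{L^{5/3}}+CK^{1/2}.$$
So $\|\zeta^2\tilde\rho\|_{L^{5/3}}\le CK^{3/10}$, and (4) gives $\tilde\rho(0)\le CK^{3/10}$. Thus $\rho(x)\le CK^{4/5}f(x)^3$ for all $x$, which forces $K\le C$. This proves $\rho\le Cf^3$, the bound on balls, and (b).

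By neutrality and Newton's theorem, the mean of $\varphi$ on the sphere $|x|=R$ is
$$\bar\varphi(R)=\int_{|y|>R}\rho(y)\big(R^{-1}-|y|^{-1}\big)\,dy. \tag{35}$$
Hence $\int_{|y|>2R}\rho\le2R\bar\varphi(R)\le CR^{-3}$ for $R\le1$, by Theorem 5.

**Part (c).** In $X=2\int\chi_\alpha P\chi_\alpha\,d\alpha$, the radii $r\ge s/2$ contribute an operator of norm at most $C/s$. The remaining part $X'$ satisfies
$$|X'u(x)|^2\le\rho(x)\int_{|x-y|<s}\frac{|u(y)|^2}{|x-y|^2}\,dy .$$
For any set $D$ we thus have $\|\mathbf 1_DX\|\le C/s+C(s\sup_D\rho)^{1/2}$. Optimising in $s$ and using (a) gives (c).

**Parts (d) and (e).** From (a) and $\int\rho=Z$ we get $\rho*|x|^{-1}\le CZ^{4/3}$. We also get $|\nabla(\rho*|x|^{-1})|\le CZ^{3/2}|x|^{-1/2}$ for $|x|\le\frac12$.

It follows that $\varphi\ge Z/(2|x|)$ for $|x|\le cZ^{-1/3}$. By Theorem 5 there is a fixed $R_1\in(0,1)$ such that $\varphi\ge c|x|^{-4}$ from that radius up to $R_1$. Hence $\varphi\ge cf^2$ for $|x|\le R_1$. By (35), $\int_{|y|>R_1}\rho\ge c$.

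Let $\zeta$ be a cut-off vanishing for $|x|\le R_1/2$ and equal to $1$ for $|x|\ge R_1$. By (3) and (34),
$$|\mu|\int\zeta^2\rho\le\int\big(\zeta^2(\varphi+Cf)+|\nabla\zeta|^2\big)\rho\le C\int_{|x|>R_1/2}\rho\le C .$$
Thus $|\mu|\le C$. This gives (d), and it gives the bounds on $V$ in (e) for a small fixed $r_0\le R_1/2$.

Finally, let $1/Z\le|x|\le r_0$. On $B(x,|x|/2)$ we have $|V|\le Cf^2$ and $|\Delta V|=4\pi\rho\le Cf^2/\ell^2$. The interior gradient estimate for Poisson's equation gives $|\nabla V(x)|\le Cf^2/\ell$. ∎
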